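\documentclass[11pt,a4paper]{article}
\usepackage{times,amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}

\title{Finite time collision for viscous fluid-solid systems with slip:\\
general shapes and arbitrary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider rigid bodies moving freely in a three-dimensional incompressible
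Navier-Stokes flow, in a bounded container, with a Navier condition on all solid
boundaries. Slip is known to remove the no-collision paradox for a ball falling
vertically on a flat wall. We prove that, for arbitrary smooth shapes and finite
energy data, only two things can prevent a body that is not neutrally buoyant from
causing a collision: a contact between osculating surfaces, or contacts that
disconnect the fluid. Neither exists for generic shapes. Every weak solution then
collides, within a time at most linear in the initial energy. Both obstructions
are real: a body with an axisymmetric underside, falling vertically on a flat wall,
collides if and only if they are absent. The key point is that the singular part of
the viscous force is the time derivative of a bounded function of the positions,
even when the contact is degenerate.
\end{abstract}

\section{Introduction}

This paper is about a basic test for any model of solids in a viscous fluid:
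does a heavy body reach the bottom of its container?

Let $S_1(t),\dots,S_N(t)$ be rigid bodies in a bounded domain $\Omega\subset\R^3$,
with constant densities $\rho_i>0$. We treat $S_0=\R^3\setminus\overline\Omega$ as
one more solid, at rest. The remaining region $F(t)$ is filled with a fluid of
density $\rho_F>0$ and viscosity $\mu>0$:
\begin{equation}\label{NS}
\rho_F(\pa_tu_F+u_F\cdot\na u_F)=\dv\Sigma-\rho_Fg\,e_3,\qquad \dv u_F=0,
\qquad \Sigma=2\mu D(u_F)-p_FI .
\end{equation}
The velocity of the $i$-th body is $u_i=U_i+\omega_i\times(x-x_{S_i})$, where
$x_{S_i}$ is its center of mass. With $m_i$ its mass, $J_i$ its inertia matrix and
$n$ the normal pointing out of the fluid,
\begin{equation}\label{Newton}
m_i\frac{dU_i}{dt}=-\int_{\pa S_i}\Sigma n-m_ig\,e_3,\qquad
\frac{d}{dt}(J_i\omega_i)=-\int_{\pa S_i}(x-x_{S_i})\times\Sigma n .
\end{equation}
Under the no-slip condition, this model fails the test. A ball never reaches a flat
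wall, either in a Stokes flow \cite{CO} or in a Navier-Stokes flow \cite{H07,HT09}.
Hocking \cite{Hocking} proposed to cure this \emph{no-collision paradox} by the
Navier condition
\begin{equation}\label{slip}
(u_F-u_i)\cdot n=0,\qquad (\Sigma n)_{\rm tan}=-\alpha_i(u_F-u_i)
\quad\text{on }\pa S_i,\quad 0\le i\le N .
\end{equation}
Here $u_0=0$, and the slip lengths $\mu/\alpha_i$ are positive and finite.

G\'erard-Varet and Hillairet justified the corresponding drag estimate for a sphere
in a Stokes flow \cite{GH12}. In order to study collisions in the full system
\eqref{NS}--\eqref{slip}, they then built weak solutions for one body, which exist
as long as there is no contact \cite{GH14}. With Wang \cite{GHW}, they proved that
contact does occur for a ball that moves along a vertical axis above a flat part of
the wall. This is the result closest to ours. Contact has also been obtained in two
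dimensions, for a disk in a symmetric configuration with Tresca conditions
\cite{HT21}, and for an elastic channel with slip under a pressure drop \cite{TW}.

In these results on rigid bodies, the gap is described by a single number. A general
body rolls and slides. It can come close to several solids at once, at points or
along curves, and the shape of each gap changes with time. To our knowledge, it was
not known whether slip leads to collision in this situation. \emph{We show here that
it does, for all smooth shapes and all finite energy data, apart from two
non-generic geometric obstructions. We also show that each obstruction can restore
the paradox.}

Section \ref{results} recalls the notion of weak solution, states the results and
outlines the argument. The proofs are organized as follows.
\begin{itemize}
\item Section \ref{reduction} reduces the flow in a gap to a two-dimensional problem.
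\item Section \ref{model} solves this problem for a homogeneous quadratic gap.
\item Section \ref{planar} builds an approximate solution for a general gap.
\item Section \ref{collision} assembles a test function and concludes.
\end{itemize}
Generic shapes are discussed in the appendix.

\section{Main results and ideas}\label{results}

\subsection{Weak solutions}

Throughout, $\Omega$ and the bodies are bounded connected open sets of class
$C^\infty$, and each body has a connected boundary. A \emph{configuration} is an
element $q\in SE(3)^N$ that places the bodies as disjoint open subsets of $\Omega$.
Configurations form a compact set $\cQ$. We denote by $\cQ_+$ the set of those
without contact, that is, for which $\overline{S_0},\dots,\overline{S_N}$ are disjoint.

For $q\in\cQ_+$, let $\cV(q)$ be the space of fields $u$ that are equal to a rigid
field $u_i$ in each body, to $0$ in $S_0$, and to a divergence-free field
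$u_F\in H^1(F)$ in $F=F(q)$, with $(u_F-u_i)\cdot n=0$ on each $\pa S_i$.
The rigid parts of $u$ define a tangent vector $\dot q$ at $q$. \emph{A dot over a
function of $q$ denotes its derivative in the direction $\dot q$.} We set
\begin{gather*}
a(u,w)=\int_F2\mu D(u_F):D(w_F)+\sum_{i=0}^N\alpha_i\int_{\pa S_i}(u_F-u_i)\cdot(w_F-w_i),
\qquad \|u\|_a^2=a(u,u),\\
\mathcal I(u,w)=\int_Fu_F\cdot(\dot w_F+u_F\cdot\na w_F),
\end{gather*}
and we write $\rho$ for the total density.

\begin{definition}\label{weak}
A weak solution without contact on $[0,T)$, $T\le\infty$, consists of a locally
Lipschitz path $q:[0,T)\to\cQ_+$ and a measurable field $u(t)\in\cV(q(t))$, whose
rigid parts are given by $dq/dt$, with the following properties.
\begin{itemize}
\item With $E_0<\infty$ the initial kinetic energy, for almost every $t$,
\begin{equation}\label{energy}
\frac12\int_\Omega\rho|u(t)|^2+\int_0^t\|u\|_a^2
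\le E_0-\int_0^t\!\!\int_\Omega\rho g\,e_3\cdot u .
\end{equation}
\item Let $w(q)\in\cV(q)$ be a family whose fluid and solid parts are smooth in
$(q,x)$, for $q$ in an open subset of $\cQ_+$. As long as $q(t)$ stays in this subset,
\begin{equation}\label{momentum}
\frac d{dt}\int_\Omega\rho u\cdot w=\rho_F\mathcal I(u,w)
+\sum_{i\ge1}\int_{S_i}\rho_iu_i\cdot\dot w_i-a(u,w)-\int_\Omega\rho g\,e_3\cdot w
\end{equation}
in the sense of distributions, the value at $t=0$ being given by the initial data.
\end{itemize}
\end{definition}

Three comments are in order.
\begin{enumerate}
\item These are the energy inequality and the weak formulation of \cite{GH14,GHW}.
As in the proofs of \cite{GHW}, the test functions follow the bodies, so they are
only Lipschitz in time. This is the time regularity used in the construction
of \cite{GH14}.
\item For $N=1$, \cite{GH14} provides a weak solution for all finite energy data
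without contact, such that either $T=\infty$ or
$\operatorname{dist}(S_1(t),\pa\Omega)\to0$ as $t\to T$. For this solution,
$T<\infty$ means collision. Our results apply to every weak solution, for any $N$,
however it is obtained.
\item Every $w\in\cV(q)$ has zero mean over $\Omega$, so
$\int_\Omega\rho w=\sum_{i\ge1}(\rho_i-\rho_F)\int_{S_i}w_i$. The work of gravity is
therefore bounded, and
\begin{equation}\label{energy2}
\|u\|^2_{L^\infty(0,T;L^2)}+\int_0^T\|u\|_a^2\le C(1+E_0).
\end{equation}
\end{enumerate}

\subsection{Main results}

Where two solids touch, their boundaries are graphs over a common tangent plane. The
Hessian of the gap between these graphs is a nonnegative quadratic form, the
\emph{relative curvature}. The solids \emph{osculate} if this form is zero.

\begin{definition}
A configuration $q\in\cQ$ is regular if $S_1$ osculates no other solid and the
fluid domain $F(q)$ is connected.
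\end{definition}

The relative curvature may have rank one, and the contact set may be infinite.
For instance, a torus lying on a flat floor is regular.

\begin{theorem}[Collision in finite time]\label{main}
Assume $g>0$ and $\rho_1\ne\rho_F$. Let $(q,u)$ be a weak solution without contact
on $[0,T)$.
\begin{enumerate}
\item[i)] If $T=\infty$, no accumulation point of $q(t)$ as $t\to\infty$ is regular.
\item[ii)] If all configurations are regular, then $T\le C(1+E_0)$, where $C$ depends
only on the shapes and on the physical constants.
\item[iii)] All configurations are regular for a residual set of shapes
$(\Omega,S_1,\dots,S_N)$, in the $C^\infty$ topology of embeddings of the boundaries.
The same is true whenever the relative curvature is positive definite at all
possible contacts.
\end{enumerate}
\end{theorem}

The last condition holds for convex bodies whose principal curvatures are larger
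than those of the container, such as small ellipsoids in any smooth domain.

Neither requirement in the definition of regularity can be dropped. To see this, take
$N=1$, write $r=|(x_1,x_2)|$, and consider the vertical translates $S_*+\delta e_3$
of a body. We assume that they are compactly contained in $\Omega$ for
$0<\delta\le\delta_0$, and that over a disk $\{r<R\}$ they are separated from a flat
part of the wall by the fluid layer
\[
0<x_3<\delta+\gamma(r).
\]
Here $\gamma\ge0$ is a smooth radial function, its zero set $Z$ is a nonempty compact
subset of $[0,R)$, and $S_*$ touches $\pa\Omega$ only at the corresponding points.

\begin{theorem}[Sharpness]\label{sharp}
In this setting, let $g>0$ and $\rho_1>\rho_F$. Consider a weak solution without
contact on $[0,T)$, starting from rest, with $S_1(t)=S_*+\delta(t)e_3$ and
$\delta(0)=\delta_0$.
\begin{enumerate}
\item[i)] If $Z=\{0\}$ and $\gamma''(0)>0$, then $T<\infty$.
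\item[ii)] In all other cases, $\delta(t)\ge e^{-C(1+t)}$ on $[0,T)$: there is no collision.
\end{enumerate}
\end{theorem}

Case i) is exactly the case where $S_*$ is regular. The profile $\gamma=r^4$
osculates the wall and traps no fluid, while $\gamma=(r^2-1)^2$ traps fluid and does
not osculate. When the body and the container are axisymmetric, solutions with
vertical motion are obtained by imposing the symmetry in the construction of
\cite{GH14}; see \cite[Section 1]{GHW}. We do not claim a converse to
Theorem \ref{main} for non-symmetric motions.

Our estimates also give collisions at nonzero speed, with no external force.

\begin{theorem}[Impact]\label{impact}
Let $N=1$ and $g=0$, and assume that all configurations are regular. There are
$c_0,C_0>0$, independent of the mass $m_1$ and of the data, with the following
property. Suppose that the body starts with velocity $V$ and no spin, and that
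\[
\|u_F(0)\|_{L^2}^2\le|V|\le c_0,\qquad m_1|V|\ge2C_0 .
\]
Then every weak solution without contact satisfies
$T\le2\operatorname{diam}(\Omega)/|V|$, and $|U_1-V|\le C_0/m_1$ almost everywhere
on $(0,T)$.
\end{theorem}

\subsection{Strategy of proof}

As in \cite{H07,GHW}, we test the momentum equation with a field that translates
the body. Theorems \ref{main} and \ref{impact} rest on the following statement.

\begin{proposition}\label{key}
Let $\mathcal K$ be a compact set of regular configurations and $e$ a unit vector.
There are a neighborhood $\cU$ of $\mathcal K$, a smooth family $w(q)\in\cV(q)$ and
a smooth function $\Psi(q)$, defined for $q\in\cU\cap\cQ_+$, such that $w=e$ in
$S_1$, $w=0$ in the other solids, and for all $u\in\cV(q)$,
\begin{equation}\label{keyest}
\|w\|_{L^2}+|\Psi|\le C,\qquad |\mathcal I(u,w)|\le C\|u\|_a^2,\qquad
|a(u,w)-\dot\Psi|\le C\|u\|_a .
\end{equation}
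The constant $C$ is independent of $q$ and of the densities.
\end{proposition}

The last bound is the difficult one, since $\|w\|_a$ is in general unbounded near
contact. When the geometry depends on one distance $\delta$, the singular part of
$a(u,w)$ has the form $\mathcal D(\delta)\dot\delta$, which is automatically a time
derivative. In general it is a one-form on $\cQ_+$ with unbounded coefficients. If
this form were far from closed, small rapid oscillations might carry the weight of
the body at a negligible cost in dissipation. We exclude this in three steps.
\begin{enumerate}
\item In a gap of width $h$, the form $a$ reduces to the dissipation of a viscous
shallow water system with friction. This suggests the multiplier $\na\log h$ of
Bresch and Desjardins \cite{BD}. It produces a potential built from $\int\log h$
and $\int|\na h|^2/h$, both of which stay bounded at contact.
\item The reduced viscosity does not satisfy the Bresch-Desjardins relation, and a
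residual $(\cof\na^2h)\na h/h$ is left. By the dichotomy of Fefferman and Phong
\cite{FP} for nonnegative functions, it is bounded in $L^2$ except near very deep
nondegenerate minima of $h$.
\item Near each such minimum we cancel the residual by an exact homogeneous solution.
The minima may be many and almost degenerate, so we need estimates on this
solution that can be summed.
\end{enumerate}
In the no-slip case, potentials that blow up at contact have been used to prevent
collision, see \cite{H07,GrH,BHPS}.

Below, $\lesssim$, $\asymp$ and $O(\cdot)$ involve constants that are uniform in $q$,
up to contact.

\section{Reduction to the gap}\label{reduction}

\subsection{A uniform Korn inequality}

\begin{lemma}\label{korn}
For $q\in\cQ_+$ and $u\in\cV(q)$, one has
$|\dot q|+\|u_F\|_{H^1(F)}+\|u_F\|_{L^2(\pa F)}\lesssim\|u\|_a$.
\end{lemma}

\begin{proof}
Let $u^k$ be a component of $u$. The derivative $\pa_ku^k$ (no summation) vanishes
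inside the solids, so it is a measure on $\R^3$ of mass $O(\|u\|_a)$. Integration
along lines gives $\|u\|_{L^1}\lesssim\|u\|_a$. This controls $\dot q$, and then the
trace of $u_F$. The $L^2$ norm is controlled by
\[
\int_F(u^k)^2=\int_{\pa F}x_kn_k(u_F^k)^2-2\int_Fx_ku^k\pa_ku^k .
\]
For the gradient, we use $|\na u|^2=2|D(u)|^2-\na u:\na u^T$. For smooth fields,
\[
\int_F\na u:\na u^T-(\dv u)^2=\sum_iB_i(u_F,u_F),\qquad
B_i(u,v)=\int_{\pa S_i}(u\cdot\na v)\cdot n-(u\cdot n)\dv v .
\]
The form $B_i$ is symmetric, since $B_i(u,v)-B_i(v,u)$ is the flux of
$\curl(v\times u)$ through a closed surface. If $v=u_F-u_i$ is tangent to $\pa S_i$,
\[
B_i(u_F,u_F)=-\int_{\pa S_i}(v\cdot\na n)\cdot v
+2\int_{\pa S_i}(v\cdot\na u_i)\cdot n+B_i(u_i,u_i).
\]
The resulting identity extends to $\cV(q)$ by density, and its right side is
$O(\|u\|_a^2)$.
\end{proof}

\subsection{Averaging across the gap}\label{charts}

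Consider a gap between a \emph{base} solid $S_b$ and an \emph{opposite} solid $S_o$.
Let $x\in B\subset\R^2$ be isothermal coordinates on a piece of $\pa S_b$, attached
to $S_b$, with conformal factor $\lambda(x)$. We parametrize the normal lines by a
variable $z$, chosen so that the resulting chart $X(x,z)$ preserves volume. Then
\begin{equation}\label{DX}
DX=\mathsf R(x)\operatorname{diag}(\lambda,\lambda,\lambda^{-2})+O(z),
\qquad \mathsf R(x)\in SO(3).
\end{equation}
We assume that the gap is $\{0<z<h(q,x)\}$, where $h$ is smooth with uniformly
bounded derivatives and
\begin{equation}\label{glaeser}
|\na h|^2\lesssim h .
\end{equation}
By Taylor's formula, \eqref{glaeser} holds as soon as $h$ is nonnegative and bounded
in $C^2$ on a fixed neighborhood of $\overline B$. We shall use it constantly.

To $u\in\cV(q)$ we associate
\[
U=(U',U_3)=DX^{-1}\,(u_F-u_b)\circ X,\qquad \bar u=\frac1h\int_0^hU'\,dz .
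\]
Conversely, we lift a smooth planar field $v(q,x)$, compactly supported in $B$, by
\[
(Lv)\circ X=DX\,(v,-z\dv v).
\]
We extend $Lv$ by zero outside the gap. It is divergence-free in $F$ and tangent to
$\pa S_b$. Its flux into $S_o$ is $-\dv(hv)\,dx$. Finally, with
$\alpha=(\alpha_b+\alpha_o)\lambda^4$ and $\mathsf T(v)=D(v)+(\dv v)I$, we set
\[
\cL v=-\dv(2\mu h\,\mathsf T(v))+\alpha v,\qquad
b(\bar u,v)=\int_B2\mu h\,\na\bar u:\mathsf T(v)+\alpha\,\bar u\cdot v
=\int_B\bar u\cdot\cL v .
\]
From now on, $\|\cdot\|$ is the norm of $L^2(B)$.

\begin{lemma}\label{reduce}
For $u\in\cV(q)$,
\begin{equation}\label{cont}
\dot h+\dv(h\bar u)=0,\qquad
\cN:=|\dot q|+\|\bar u\|+\|\sqrt h\,\na\bar u\|\lesssim\|u\|_a .
\end{equation}
Let $\Lambda=\sum_{k\le2}h^{(k+1)/2}|\na^kv|$ and
$\Gamma=\sup_B(h|\na v|+\sqrt h\,\Lambda)$. Then $\|Lv\|_{L^2(F)}\lesssim\|\Lambda\|$, and
\begin{gather}
|\mathcal I(u,Lv)|\lesssim\Gamma\|u\|_a^2
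+\|u\|_a\,\big\|h|\dot v|+h^2|\na\dot v|\big\|,\label{redI}\\
a(u,Lv)=b(\bar u,v)+\int_BY\cdot v+O(\|\Lambda\|\,\|u\|_a).\label{reda}
\end{gather}
Here $Y_j=\alpha_o\lambda^2(u_b-u_o)\cdot\pa_jX$, evaluated at $z=0$, so that
$\|Y\|_{C^1}\lesssim|\dot q|$.
\end{lemma}

\begin{proof}
We have $\dv U=0$, with $U_3=0$ at $z=0$ and $U_3=\dot h+U'\cdot\na h$ at $z=h$.
This gives the continuity equation. Set
\[
u^*(x)=|\dot q|+\sup_{0<z<h}|U|,\qquad G(x)=\Big(\int_0^h|\na U|^2dz\Big)^{1/2}.
\]
The oscillation of $U$ along a vertical segment is at most $\sqrt h\,G$. Hence
$\|u^*\|+\|G\|\lesssim\|u\|_a$ by Lemma \ref{korn}. Moreover,
\begin{equation}\label{gradbar}
h\na\bar u=\int_0^h\na_xU'\,dz+(U'|_{z=h}-\bar u)\otimes\na h
=\int_0^h\na_xU'\,dz+O(hG),
\end{equation}
which completes \eqref{cont}.

By \eqref{DX}, $|Lv|\lesssim\Lambda h^{-1/2}$ and
\[
\mathsf R^T\,\na(Lv)\,\mathsf R=\operatorname{diag}(\na v,-\dv v)+O(\Lambda h^{-1/2}).
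\]
This gives the $L^2$ bound, and $h(|Lv|+|\na Lv|)\lesssim\Gamma$. As the chart moves
with $S_b$, the derivative of $Lv$ in the direction $\dot q$ is
$L\dot v-u_b\cdot\na Lv+\omega_b\times Lv$. Since $|u_F|\lesssim u^*$ in the gap,
\eqref{redI} follows.

The diagonal blocks of $\mathsf R^T\na(u_F-u_b)\mathsf R$ are $\na_xU'$ and
$-\dv_xU'$, up to $O(|U|+h|\na U|)$. Therefore
\[
D(u_F):D(Lv)=\na_xU':\mathsf T(v)+O\big(\Lambda h^{-1/2}|\na U|+\Lambda h^{-1}|U|\big).
\]
By \eqref{gradbar}, the integral in $z$ is
$h\na\bar u:\mathsf T(v)+O(\Lambda(G+u^*))$. On both faces of the gap, the area
element is $(\lambda^2+O(\sqrt h))dx$, and
\[
Lv=DX(x,0)(v,0)+O(\Lambda),\qquad U'=\bar u+O(\sqrt h\,G).
\]
Write $u_F-u_o=(u_F-u_b)+(u_b-u_o)$ on the upper face. The two friction terms then
add up to $\int_B\alpha\bar u\cdot v+Y\cdot v+O(\Lambda(G+u^*))$. This proves \eqref{reda}.
\end{proof}

\section{A homogeneous problem}\label{model}

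In this section and the next one, $\xi$ is a variable in $\R^2$. Let $A$ be a
positive definite $2\times2$ matrix whose largest eigenvalue is $\asymp1$, and let
$\alpha\asymp1$ be a constant. We set
\[
H(\xi)=\tfrac12\,\xi\cdot A\xi,\qquad\eps=\sqrt{\det A},\qquad\text{so that}\quad
|\na H|\lesssim\sqrt H,\quad|\xi|\lesssim\sqrt H/\eps .
\]
We denote by $\cL_H$ the operator $\cL$ with $h$ replaced by $H$. If $f$ is
homogeneous of degree $-2$, let $\av f$ be its integral over the unit circle. Then
\begin{equation}\label{polar}
\int_{\R^2}f\,k(H)=\frac{\av f}2\int_0^\infty k(s)\frac{ds}s,\qquad
\av f=\sum_\pm\int_\R f(\xi_1,\pm1)\,d\xi_1,\qquad\av{1/H}\asymp1/\eps .
\end{equation}
Also $\av{\dv V}=0$ if $V$ is homogeneous of degree $-1$, so we may integrate by
parts inside $\av\cdot$.

\begin{lemma}\label{homog}
There are smooth functions $\psi$ and $\Pi$ on $\R^2\setminus\{0\}$, homogeneous of
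degrees $2$ and $-2$, such that
\begin{equation}\label{modeleq}
\cL_H\big(H^{-1}\na^\perp\psi\big)+H\na\Pi=2\mu\,\eps^2\xi/H .
\end{equation}
Set $M_0=\sum_{k\le3}H^{k/2-1}|\na^k\psi|$ and
$M=\eps+M_0+H|\Pi|+H^{3/2}|\na\Pi|$. Then
\begin{equation}\label{modelest}
\sup M_0^2+\av{M^2/H}\lesssim\eps .
\end{equation}
Moreover, $\psi$ and $\Pi$ depend smoothly on $(A,\alpha)$. These functions and their
first derivatives in $(A,\alpha)$ are bounded in $C^3(\mathbb S^1)$ by a fixed power
of $1/\eps$, up to a constant.
\end{lemma}

\begin{proof}
\emph{Step 1: existence.} For $\psi$ homogeneous of degree $2$, with
$\psi|_{\mathbb S^1}\in H^2$, put $W=H^{-1}\na^\perp\psi$. Consider the symmetric form
\[
\mathsf B(\psi,\tilde\psi)=\av{2\mu H\,\na\tilde W:\mathsf T(W)+\alpha W\cdot\tilde W}.
\]
Since $\na W:\na W^T-(\dv W)^2=\dv(W\cdot\na W-W\dv W)$,
\[
2\av{H|D(W)|^2}=\av{H|\na W|^2}+\av{H(\dv W)^2}+O\big(\av{\sqrt H\,|W||\na W|}\big).
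\]
Thus $\av{H|\na W|^2+|W|^2}\lesssim\mathsf B(\psi,\psi)$, uniformly in $\eps$. As
$2\psi=\xi\cdot\na\psi$, the form is coercive on $H^2(\mathbb S^1)$. The Lax-Milgram
lemma gives a unique $\psi$ such that
\[
\mathsf B(\psi,\tilde\psi)=2\mu\av{\eps^2H^{-1}\xi\cdot\tilde W}
\quad\text{for all }\tilde\psi .
\]
Since $|\eps^2\xi/H|\lesssim\eps/\sqrt H$, we have $\av{|W|^2}\lesssim\eps$.

The variational equation is a nondegenerate fourth order ODE on the circle, so $\psi$
is smooth. It says that $V=H^{-1}(2\mu\eps^2\xi/H-\cL_HW)$ is curl-free. This field is
homogeneous of degree $-3$, so it is the gradient of $\Pi=-\xi\cdot V/2$. This
proves \eqref{modeleq}.

On the circle, $\eps^2\lesssim H\lesssim1$. The derivatives of the coefficients of
the ODE, the inverse of its leading coefficient and the inverse of the coercivity
constant are therefore bounded by powers of $1/\eps$. Differentiating the ODE with
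respect to the parameters gives the last assertion.

\emph{Step 2: uniform bounds.} We use the principal axes of $A$, the first one
corresponding to the largest eigenvalue. By uniqueness, $\psi$ is odd in $\xi_1$.
The function $H$ increases with $|\xi_1|$ and $H\gtrsim\xi_1^2$, so
\[
\frac{|\psi|}{H^{3/2}}\lesssim\frac1{\xi_1}\int_0^{\xi_1}\frac{|\pa_1\psi|}H .
\]
Hardy's inequality on the lines $\xi_2=\pm1$ yields
$\av{\psi^2/H^3}\lesssim\av{|W|^2}\lesssim\eps$.

Each point $\xi$ of $\mathcal A=\{1\le H\le4\}$ is the center of a disk $D_\xi$ of
fixed radius contained in $\{1/2\le H\le8\}$. In this disk, $\curl V=0$ is an
elliptic equation for $\psi$ with principal part $\mu H^{-1}\Delta^2$. Its
coefficients are bounded in every $C^k$, uniformly in $\eps$, and its source is
$O(\eps)$ in every $C^k$. Interior estimates give
\[
M_0(\xi)^2\lesssim\eps^2+\int_{D_\xi}\psi^2 .
\]
Hence $\sup M_0^2\lesssim\eps$. Integrating over $\mathcal A$, whose area is
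$O(1/\eps)$, we also get $\av{M_0^2/H}\lesssim\eps$.

By \eqref{modeleq}, $H^{3/2}|\na\Pi|\lesssim\eps+M_0$. Finally
$\pa_1(\xi_1H)\ge H$, so $\av{H\Pi^2}\le2\av{|\xi_1|H|\Pi||\pa_1\Pi|}$. It follows
that $\av{H\Pi^2}\lesssim\av{H^2|\na\Pi|^2}\lesssim\eps$.
\end{proof}

\section{The multiplier in a general gap}\label{planar}

Let $B=I_1\times I_2$ be a rectangle centered at the origin. We are given smooth
functions $h(q,x)>0$, $\varphi(q,x)$ and $\alpha(x)$ on a fixed neighborhood of
$\overline B$, each of their derivatives being uniformly bounded. We assume that
\begin{equation}\label{hyp}
\pa_1^2h,\ \Delta h,\ \alpha\gtrsim1,\qquad
\operatorname{supp}\varphi\subset\tfrac13B,\qquad
\pa_1h=0\ \text{ on a graph }\ x_1=\kappa(q,x_2)\in\tfrac13I_1 .
\end{equation}
We write $s=x_1-\kappa$, $y=x_2$ and $h_0(y)=h(\kappa,y)$. Then $h-h_0\asymp s^2$.

\begin{proposition}\label{multiplier}
There are a smooth field $v(q,x)$, supported in a fixed compact subset of $B$, and a
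smooth function $\Psi(q)$ with the following properties.
\begin{enumerate}
\item[a)] The function $\dv(hv)-\varphi$ vanishes for $x_1\in\frac12I_1$, and each of
its derivatives in $(q,x)$ is uniformly bounded.
\item[b)] $\Lambda+|\Psi|\lesssim1$, and $|\int_BY\cdot v|\lesssim\|Y\|_{C^1}$ for all $Y$.
\item[c)] If $\bar u\in H^1(B)$ and $\dot h+\dv(h\bar u)=0$, then
$\big\|h|\dot v|+h^2|\na\dot v|\big\|+|b(\bar u,v)-\dot\Psi|\lesssim\cN$.
\end{enumerate}
\end{proposition}

The proof takes up this section. Note that the continuity equation implies
$\|\dot h/\sqrt h\|\lesssim\cN$.

\subsection{The entropy multiplier}

Let $\sigma=\varphi/\Delta h$, and let $\theta(x_1)\in C_c^\infty(I_1)$ be equal to $1$ on
$\frac12I_1$. We define
\[
v^\flat=\sigma\na\log h+v',\qquad v'=-\na\sigma+\theta\,\frac Qh\,e_1,\qquad
Q=\int_\kappa^{x_1}h\,\Delta\sigma\,dx_1' .
\]
Then $\dv(hv^\flat)=\varphi+\theta'Q$, which gives a) for $v^\flat$.

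Since $h$ increases with $|s|$ and $|s|\lesssim\sqrt h$, we have
$|\na^kQ|\lesssim h^{(3-k)/2}$ for $k\le2$. Thus
$|v'|+|\na v'|+\sqrt h\,|\na^2v'|\lesssim1$, and $\cL v'=O(1)$. Next, $hv^\flat$ has
bounded derivatives in $(q,x)$ and is $O(\sqrt h)$. Hence $\Lambda\lesssim1$ for
$v^\flat$, and
\[
h|\dot v^\flat|+h^2|\na\dot v^\flat|\lesssim|\dot q|+|\dot h|/\sqrt h .
\]
Also $\int_B|\log h|\lesssim1$, because $h\gtrsim s^2$. An integration by parts then
gives $|\int Y\cdot v^\flat|\lesssim\|Y\|_{C^1}$.

To compute $b(\bar u,v^\flat)$, we use two identities that are checked by expanding
both sides:
\[
\dv(h\na^2\log h)=h\na\Big(\frac{\Delta h}h-\frac{|\na h|^2}{2h^2}\Big),\qquad
\na(h\Delta\log h)=\dv(h\na^2\log h)+f,
\]
where
\[
f=\frac{(\cof\na^2h)\na h}h,\qquad\cof\na^2h=(\Delta h)I-\na^2h .
\]
The terms in which a derivative falls on $\sigma$ or $\alpha$ are bounded, by
\eqref{glaeser}. We obtain
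\[
\cL v^\flat=-h\na(\sigma P)-2\mu\sigma f+O(1),\qquad
P=\frac\alpha h+4\mu\frac{\Delta h}h-2\mu\frac{|\na h|^2}{h^2}.
\]
By the continuity equation, $-\int h\bar u\cdot\na(\sigma P)=-\int\sigma P\dot h$.
We introduce the bounded function
\[
\Psi^\flat=\int_B\sigma\Big(2\mu\frac{|\na h|^2}h-\alpha\log h\Big).
\]
Differentiating and integrating by parts,
\[
\dot\Psi^\flat=-\int_B\sigma P\dot h-4\mu\int_B\na\sigma\cdot\na h\,\frac{\dot h}h+O(|\dot q|)
=-\int_B\sigma P\dot h+O(\cN).
\]
Therefore
\begin{equation}\label{first}
b(\bar u,v^\flat)=\dot\Psi^\flat-2\mu\int_B\sigma f\cdot\bar u+O(\cN).
\end{equation}
The norm $\|f\|$ diverges logarithmically at a nondegenerate contact. The rest of the
proof removes this term.

\subsection{Localization of the residual}

Let $(x^m)$ be the local minima of $h$ in $\frac12B$ at which $A_m=\na^2h(x^m)$ is
positive definite. We write $y_m$ for the second coordinate of $x^m$, and set
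\[
\delta_m=h(x^m),\quad\eps_m=\sqrt{\det A_m},\quad\tau_m=c_1\eps_m^p,\quad
H_m=\tfrac12(x-x^m)\cdot A_m(x-x^m).
\]
The exponent $p\ge8$ is a large absolute constant, and $c_1>0$ is then chosen small.
Let $\chi$ be smooth, with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. We put
\[
\eta_m=\chi(H_m/\tau_m)\big(1-\chi(H_m/\delta_m)\big).
\]
This function is supported in $\{\delta_m\le H_m\le2\tau_m\}$, where
$|x-x^m|\lesssim\sqrt{c_1}\,\eps_m^{p/2-1}$. On the other hand, $h$ is strictly convex
on a disk centered at $x^m$ of radius $\asymp\eps_m^2$. For small $c_1$ the supports
of the $\eta_m$ are thus disjoint. Indeed, if two of them met, both minima would lie
in the disk associated with the larger $\eps_m$.

\begin{lemma}\label{localize}
One has $\sum_m\eps_m^{1/2}\lesssim1$ and $\|\sigma f\,(1-\sum_m\eta_m)\|\lesssim1$.
\end{lemma}

\begin{proof}
\emph{Step 1: counting the minima.} We denote derivatives of $h$ by the indices $1,2$.
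The functions
\[
j=h_2-\frac{h_{12}}{h_{11}}h_1,\qquad d=\frac{\det\na^2h}{h_{11}}
\]
are equal to $h_0'$ and $h_0''$ on $\{s=0\}$. In particular, the $y_m$ are distinct
critical points of $h_0$, with $h_0''(y_m)\asymp\eps_m^2$. If an interval of length
$\ell$ contains nine critical points, Rolle's theorem gives $|h_0''|\lesssim\ell^8$ on
it. So there are $O(1+\eps^{-1/4})$ minima with $\eps_m\ge\eps$. Summation over dyadic
values of $\eps$ proves the first bound.

\emph{Step 2: size of $f$.} We have $\pa_1j=-h_1\pa_1(h_{12}/h_{11})=O(|s|)$. Thus
$j=h_0'+O(s^2)$, and $d=h_0''+O(|s|)$. Since
$(\cof\na^2h)\na h=(d\,h_1-h_{12}j,\ h_{11}j)$,
\begin{equation}\label{sizef}
|f|\lesssim1+\frac{|h_0'|}h+\frac{|h_0''|}{\sqrt h}.
\end{equation}

\emph{Step 3: a dichotomy.} Fix $y\in\frac13I_2$, and let
$\varrho=\max(h_0^{1/4},|h_0''|^{1/2})$ at this point. For $|t|$ less than a fixed constant,
\[
0\le h_0(y+t)\le h_0+h_0't+\tfrac12h_0''t^2+\tfrac16h_0'''t^3+Ct^4 .
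\]
Take $t=\pm c\varrho$ and $\pm2c\varrho$, with $c$ a small constant. This gives
$|h_0'|\lesssim\varrho^3$ and $|h_0'''|\lesssim\varrho$. Taking $t=\pm ch_0^{1/4}$ gives
$h_0''\ge-C\sqrt{h_0}$. Let $K$ be a large constant.

If $|h_0''|\le K\sqrt{h_0}$, then $|h_0'|\lesssim h_0^{3/4}$, and by \eqref{sizef},
\[
\int_{I_1}|f|^2dx_1\lesssim1+|h_0'|^2h_0^{-3/2}+|h_0''|^2h_0^{-1/2}\lesssim1 .
\]
These values of $y$ give a bounded contribution.

Otherwise, $h_0''=\varrho^2>K\sqrt{h_0}$. Then $\varrho^2/2\le h_0''(y+t)\le2\varrho^2$
for $|t|\le c\varrho$, with $c$ independent of $K$. The inequality
$0\le h_0+h_0't+\varrho^2t^2$, with $|t|=\sqrt{h_0}/\varrho\le\varrho/K$, gives
$|h_0'|\le2\varrho\sqrt{h_0}$. So $h_0'$ vanishes within distance $4\varrho/K$ of $y$.
For large $K$, this zero is one of the $y_m$, with $\eps_m\asymp\varrho$. We assign $y$
to this index $m$.

\emph{Step 4: summation.} Let $J_m$ be the set of $y$ assigned to $m$. By Step 3 and
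\eqref{sizef}, on $I_1\times J_m$,
\[
|f|^2\lesssim1+\eps_m^2/h,\qquad h-\delta_m\asymp s^2+\eps_m^2(y-y_m)^2 .
\]
In this set, $\{h\le t\}$ has area $O(t/\eps_m)$, and $|x-x^m|\lesssim\sqrt h/\eps_m$.
Where $h\le\tau_m/2$, Taylor's formula gives
$|h-\delta_m-H_m|\le Ch^{3/2}\eps_m^{-3}\le h/4$. Hence $\eta_m=1$ wherever
$4\delta_m\le h\le\tau_m/2$. The integral of $\eps_m^2/h$ over the rest of
$I_1\times J_m$ is
\[
O\big(\eps_m(1+|\log\tau_m|)\big)=O(\eps_m^{1/2}).
\]
We conclude by Step 1.
\end{proof}

\subsection{The correctors}

Let $\psi_m,\Pi_m$ be given by Lemma \ref{homog} for $A_m$ and $\alpha(x^m)$, and
evaluated at $\xi=x-x^m$. We set
\[
v_m=\sigma(x^m)\,h^{-1}\na^\perp(\eta_m\psi_m),\qquad P_m=\sigma(x^m)\,\eta_m\Pi_m .
\]
Note that $\dv(hv_m)=0$. By \eqref{polar},
\[
\int P_m=\sigma(x^m)\av{\Pi_m}\,k(\delta_m/\tau_m),\qquad
k(t)=\frac12\int_0^\infty\chi(t')\big(1-\chi(t'/t)\big)\frac{dt'}{t'} .
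\]
The function $k$ is smooth, vanishes for $t\ge2$, and is $O(1+|\log t|)$. We define
\[
\Psi_m=\sigma(x^m)\av{\Pi_m}\,\tau_m\int_{\delta_m/\tau_m}^\infty k,\qquad
v=v^\flat+\sum_mv_m,\qquad\Psi=\Psi^\flat+\sum_m\Psi_m .
\]
The $m$-th terms vanish unless $x^m\in\frac13B$ and $2\tau_m>\delta_m\ge\min h$. Near a
given $q$, they thus come from finitely many nondegenerate minima, which move
smoothly. So $v$ and $\Psi$ are smooth.

We now fix $m$. We drop the index from $\eps,\delta,\tau,H,\eta$, and let $M$ be as in
Lemma \ref{homog}.

\emph{Step 1: size.} On the support of $\eta$, we have $|\na^l\eta|\lesssim H^{-l/2}$.
Taylor's formula gives $h\asymp H$ there and, for $l\le2$,
\begin{equation}\label{compare}
H^{l/2}\big|\na^l(h/H-1)\big|\lesssim\frac\delta H+\frac{\sqrt H}{\eps^3}
\lesssim\vartheta:=\frac\delta H+\sqrt{\frac H\tau}.
\end{equation}
By \eqref{modelest}, $|\na^lv_m|\lesssim\eps^{1/2}h^{-(l+1)/2}$ for $l\le2$, and
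$\av{|\Pi_m|}\le\av{M/H}\lesssim1$. Using \eqref{polar}, we deduce
$\|v_m\|_{L^1}+|\Psi_m|\lesssim\eps$.

\emph{Step 2: equation.} Let $R_m=\cL v_m+h\na P_m-2\mu\eta\sigma f$. We claim that
\begin{equation}\label{Rm}
|R_m|\lesssim\vartheta\,M/\sqrt H\quad\text{on }\{\delta\le H\le2\tau\}.
\end{equation}
Each term of $R_m$ is $O(M/\sqrt H)$. The terms containing a derivative of $\eta$ are
supported where $\vartheta\gtrsim1$. In the other terms, we replace $h$ by $H$, $f$ by
$\eps^2\xi/H$, and $\alpha,\sigma$ by their values at $x^m$. The result is zero, by
\eqref{modeleq}. The replacement of $h$ is allowed by \eqref{compare}, and that of
$\alpha,\sigma$ by $|\xi|\lesssim\vartheta$. That of $f$ is allowed because
\[
hf=\eps^2\xi+O(|\xi|^2),\qquad
|\xi|^2/H\lesssim\eps^{-2}\lesssim\eps/\sqrt\tau\le\vartheta M/\sqrt H .
\]
This proves \eqref{Rm}. The integral of $\vartheta^2$ against $dH/H$ over
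$(\delta,2\tau)$ is bounded. So \eqref{polar} and \eqref{modelest} give
$\|R_m\|\lesssim\eps^{1/2}$, and
\begin{equation}\label{second}
b(\bar u,v_m)=-\int_BP_m\dot h+2\mu\int_B\eta\,\sigma f\cdot\bar u+O(\eps^{1/2}\cN).
\end{equation}

\emph{Step 3: work of the pressure.} Since $\na h(x^m)=0$, we have
$\dot\delta=\dot h(x^m)$. By the implicit function theorem, the derivatives of
\begin{equation}\label{params}
x^m,\quad A_m,\quad\alpha(x^m),\quad\sigma(x^m),\quad\log\tau
\end{equation}
in the direction $\dot q$ are $O(\eps^{-4}|\dot q|)$. The partial derivative of
$\Psi_m$ in $\delta$ is $-\int P_m$. By the last assertion of Lemma \ref{homog}, there
is an exponent $p_0$, independent of $p$, such that
\[
\dot\Psi_m=-\dot\delta\int P_m+O(\tau\eps^{-p_0}|\dot q|).
\]
Moreover $|\dot h-\dot\delta|\lesssim|\dot q||\xi|$, and
$\int|P_m||\xi|\lesssim\sqrt\tau/\eps$. For large $p$, it follows that
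\begin{equation}\label{third}
-\int_BP_m\dot h=\dot\Psi_m+O(\eps|\dot q|).
\end{equation}

\emph{Step 4: derivative in $q$.} There are three contributions to
$h|\dot v_m|+h^2|\na\dot v_m|$.
\begin{itemize}
\item The factor $1/h$ contributes $O(\eps^{1/2}(|\dot h|/\sqrt h+|\dot q|))$.
\item The parameter $\delta$ in $\eta$ contributes $O(|\dot q|M/\sqrt H)$, on the set
$\{\delta\le H\le2\delta\}$.
\item The parameters \eqref{params} contribute $O(\eps^{-p_0}|\dot q|)$, after
increasing $p_0$ if needed, on a set of area $O(\tau/\eps)$.
\end{itemize}
For large $p$, each contribution has $L^2$ norm $O(\eps^{1/2}\cN)$.

All these bounds can be summed over $m$, by Lemma \ref{localize}. This gives a), b)
and the first half of c). Adding \eqref{first}, \eqref{second} and \eqref{third}, we find
\[
b(\bar u,v)=\dot\Psi-2\mu\int_B\Big(1-\sum_m\eta_m\Big)\sigma f\cdot\bar u+O(\cN)
=\dot\Psi+O(\cN),
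\]
again by Lemma \ref{localize}. Proposition \ref{multiplier} is proved.\qed

\section{Collision}\label{collision}

\subsection{The test function}

We prove Proposition \ref{key}. It is enough to work near one regular configuration
$q_*$. Indeed, local pairs $(w,\Psi)$ can be glued by a partition of unity in $q$. By
Lemma \ref{korn}, the derivatives of the partition add $O(\|u\|_a^2)$ to $\mathcal I$
and $O(\|u\|_a)$ to $\dot\Psi$.

\emph{Step 1: charts.} Let $\mathcal C\subset\pa S_1$ be the compact set where $S_1$
touches another solid at $q_*$. As the boundaries are smooth, exactly one other solid
passes through each point of $\mathcal C$. Around such a point, take a chart as in
paragraph \ref{charts}, with base $S_1$. The gap $h$ is smooth in $(q,x)$, by the
implicit function theorem. At $q_*$, its Hessian at the origin is nonnegative and
nonzero. After a rotation of the coordinates, $\pa_1^2h$ and $\Delta h$ are positive
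there. Choose $I_1$ small, then $I_2$ and the neighborhood of $q_*$ smaller. The
conditions on $h$ in \eqref{hyp} then hold.

We cover $\mathcal C$ by the middle thirds of finitely many such rectangles $B_k$,
with charts $X_k$ and gaps $h_k$. Let $\theta_k$ be smooth functions on $\pa S_1$,
supported in these middle thirds, whose sum is $1$ near $\mathcal C$.

\emph{Step 2: normal components.} Let $w^0=\frac12\curl(\zeta\,e\times x)$, where $\zeta$
is a cutoff attached to $S_1$ and equal to $1$ near $\overline{S_1}$. We take its
support so close to $S_1$ that, for $q$ near $q_*$, it meets the other solids only
above $\{\sum\theta_k=1\}$. On the upper face of the $k$-th gap, write
$\theta_k\,w^0\cdot n\,dS=\varphi_k\,dx$. Proposition \ref{multiplier}, applied to
$\varphi_k$, gives a field $v^k$ and a function $\Psi^k$. Set
\[
r_k=\dv(h_kv^k)-\varphi_k,\qquad w^k\circ X_k=DX_k\,\big(0,0,r_k\,\zeta_0(z/h_k)\big),
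\]
where $\zeta_0$ is smooth, equal to $0$ on $[0,\frac13]$ and to $1$ on $[\frac23,1]$.
The flux densities of $Lv^k$ and $w^k$ through the upper face are $-\varphi_k-r_k$ and
$r_k$. Hence the field $w^0+\sum_k(Lv^k+w^k)$ has normal component $e\cdot n$ on
$\pa S_1$, and $0$ on the other boundaries.

\emph{Step 3: divergence.} By a), $h_k\gtrsim1$ on the support of $r_k$. So the $w^k$
have uniformly bounded derivatives in $(q,x)$. Moreover, for $q$ near $q_*$,
$\sum\dv w^k$ is supported in a fixed compact subset of $F(q_*)$. Its integral is
$\sum\int r_k=-\sum\int\varphi_k$. This vanishes, because $w^0$ has zero flux through
the boundary of each solid.

\emph{Since $F(q_*)$ is connected}, this compact set lies in a smooth connected domain
$\mathcal O\Subset F(q_*)$. The Bogovskii operator of $\mathcal O$
\cite[Section III.3]{Galdi} is a linear right inverse of the divergence on functions
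of zero mean. It preserves $C_c^\infty(\mathcal O)$ and is bounded from $H^l_0$ to
$H^{l+1}_0$ for all $l$. It gives a field $w^\sharp$, supported in $\mathcal O$, with
bounded derivatives in $(q,x)$ and $\dv w^\sharp=-\sum\dv w^k$. We finally set
\[
w_F=\sum_kLv^k+\Big(w^0+\sum_kw^k+w^\sharp\Big),\qquad\Psi=\sum_k\Psi^k .
\]
For $q$ near $q_*$ we have $\mathcal O\Subset F(q)$, and $w\in\cV(q)$. The bracket has
bounded derivatives. Together with the solid parts of $w$, it contributes
$O(\|u\|_a^2)$ to $\mathcal I$ and $O(\|u\|_a)$ to $a$, by Lemma \ref{korn}. The terms
$Lv^k$ are handled by Lemma \ref{reduce} and Proposition \ref{multiplier}. This proves
\eqref{keyest}.\qed

\subsection{Proof of Theorems \ref{main} and \ref{impact}}

We use $w$ in \eqref{momentum}. As long as $q(t)\in\cU$,
\begin{equation}\label{impulse}
\frac d{dt}\Big(m_1U_1\cdot e+\rho_F\int_Fu\cdot w+\Psi\Big)
=-(\rho_1-\rho_F)|S_1|\,g\,e_3\cdot e+O\big(\|u\|_a+\|u\|_a^2\big).
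\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Take $e=e_3$, and suppose that $q(t)\in\cU$ during a time interval of length $\ell$.
By \eqref{impulse} and \eqref{energy2}, $\ell\lesssim1+E_0+\sqrt{\ell(1+E_0)}$. Hence
\begin{equation}\label{stay}
\ell\lesssim1+E_0 .
\end{equation}
With $\mathcal K=\cQ$, this proves ii).

Now let $T=\infty$, and suppose that $q(t_n)$ tends to a regular $q_*$ with
$t_n\to\infty$. Take $\mathcal K=\{q_*\}$. By Lemma \ref{korn} and \eqref{energy2},
$|\dot q|\in L^2(0,\infty)$. So for any fixed $\ell$, the path stays in $\cU$ during
$[t_n,t_n+\ell]$ when $n$ is large. This contradicts \eqref{stay} and proves i).
Part iii) is proved in the appendix.
\end{proof}

\begin{proof}[Proof of Theorem \ref{impact}]
Let $t<T$ with $t\le2\operatorname{diam}(\Omega)/|V|$. Let $\mathcal P$ be the essential
supremum of $m_1|U_1-V|$ on $(0,t)$. Since
$\frac{m_1}2(|V|^2-|U_1|^2)\le|V|\mathcal P$, inequality \eqref{energy} bounds the
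energy of the fluid and the dissipation on $(0,t)$ by $C|V|(1+\mathcal P)$. We
integrate \eqref{impulse} for the three coordinate vectors $e$:
\[
\mathcal P\le C\Big(1+|V|(1+\mathcal P)+\sqrt{t|V|(1+\mathcal P)}\Big).
\]
The constant does not depend on $m_1$, and $t|V|$ is bounded. For small $c_0$, we get
$\mathcal P\le C_0$. If $m_1|V|\ge2C_0$, the body thus moves in the direction of $V$ with
speed at least $|V|/2$. It cannot do so in $\Omega$ for a time
$2\operatorname{diam}(\Omega)/|V|$.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}

The energy inequality gives $\delta(t)\le\delta_0$. In case i), all the configurations
with $0\le\delta\le\delta_0$ are regular, by Lemma \ref{connected}. So
Theorem \ref{main} applies.

We turn to ii). We use Lemma \ref{reduce} with the wall as base, $X$ the identity and
$h=\delta+\gamma$. For $B$ we take a disk of radius slightly less than $R$. Let $\theta$
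be a radial cutoff in $B$, equal to $1$ on an open disk that contains the contact set. Put
\[
v=-\frac{(x_1,x_2)}{2h},\qquad\mathcal M(\delta)=1+\int_B\theta\,\frac{r^2}h .
\]
For the field $\theta v$, we have $\Lambda\lesssim1+r/\sqrt h$. Hence
$\|\Lambda\|^2\lesssim\mathcal M$, and $\Gamma\lesssim1+\sup r|\gamma'|/h$. We claim that
\begin{equation}\label{GammaM}
\Gamma+|\log\delta|\lesssim\mathcal M .
\end{equation}
If $\gamma$ vanishes at some $r_0>0$, then $\gamma\lesssim(r-r_0)^2$ and
$\mathcal M\gtrsim\delta^{-1/2}$. The same lower bound holds if $\gamma=O(r^8)$. In both
cases, \eqref{glaeser} gives $\Gamma\lesssim\delta^{-1/2}$. In the remaining case, the
only zero of $\gamma$ is $r=0$, and it has order $4$ or $6$. Then
$r|\gamma'|\lesssim\gamma\lesssim r^4$, so $\Gamma\lesssim1$ and
$\mathcal M\gtrsim|\log\delta|$. This proves \eqref{GammaM}.

Choose a smooth function $\zeta(\delta,x)$ on the fluid domain that is equal to $1$ on
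$\pa S_1$, to $0$ on $\pa\Omega$, and to $x_3/h$ in the gap over $B$. Away from the
contact set the boundaries stay apart, so the derivatives of $\zeta$ can be taken
uniformly bounded there. Let $w=\frac12\curl(\zeta\,e_3\times x)$ in $F$, and $w=e_3$ in
$S_1$. Then $w\in\cV(q)$, and $w_F-L(\theta v)$ has bounded derivatives.

By the continuity equation, the angular mean of the radial part of $\bar u$ is
$\dot\delta\,v$. Therefore
\[
\|\dot\delta\,v\|\le\|\bar u\|,\qquad b(\bar u,\theta v)=\dot\delta\,b(v,\theta v),\qquad
b(v,\theta v)\ge\alpha\int_B\theta|v|^2-C=-\frac\alpha4\mathcal M'(\delta)-C .
\]
Moreover $Y=0$, since the motion is vertical, and
$h|\dot v|+h^2|\na\dot v|\lesssim|\dot\delta|(1+|v|)$. Lemma \ref{reduce} and
\eqref{GammaM} now give
\[
\|w\|_{L^2}^2\lesssim\mathcal M,\qquad|\mathcal I(u,w)|\lesssim\mathcal M\|u\|_a^2,\qquad
a(u,w)=\dot\delta\,b(v,\theta v)+O\big(\sqrt{\mathcal M}\,\|u\|_a\big).
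\]
We integrate \eqref{momentum} in time, and note that
\[
-\int_0^t\dot\delta\,b(v,\theta v)\,dt'=\int_{\delta(t)}^{\delta_0}b(v,\theta v)\,d\delta
\ge\frac\alpha4\mathcal M(\delta(t))-C .
\]
With Young's inequality and \eqref{energy2}, we obtain
\[
\mathcal M(\delta(t))\lesssim1+t+\int_0^t\mathcal M(\delta)\,\|u\|_a^2 .
\]
By Gronwall's lemma and \eqref{energy2}, $\mathcal M(\delta(t))\lesssim1+t$. The lower
bound on $\delta$ follows from \eqref{GammaM}.\qed

\appendix
\section{Generic shapes}

\begin{lemma}\label{connected}
If a configuration has finitely many contact points, its fluid domain is connected.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the contact set. For $i\ge1$, the surface
$\pa S_i\setminus\mathcal C$ is connected and has fluid on its outer side. So it borders
a single component $F_i$ of $F$. To each component $F'$ of $F$, add the sets
$\overline{S_i}\setminus\mathcal C$ for which $F_i=F'$. The resulting sets are open, and
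they partition the connected set $\Omega\setminus\mathcal C$. Hence there is only one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, iii)]
A contact with positive definite relative curvature is isolated. The second assertion
thus follows from Lemma \ref{connected}.

For the first one, we use the multijet transversality theorem
\cite[Theorem II.4.13]{GG}. It implies that, for a residual set of embeddings of a
closed surface, the jets at $k$ distinct points avoid any given countable union of
submanifolds of codimension larger than $2k$. We apply it to the disjoint union of the
boundaries, and to two sets of jets for each pair of solids. Both sets are
semialgebraic in local coordinates, hence countable unions of submanifolds.

At an osculating contact, the gap is nonnegative and has zero Hessian, so its third
derivatives vanish too. The two surfaces then agree to order three after a rigid
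motion. This is a condition of codimension at least $3+2+3+4-6=6>4$ on the $3$-jets at
two points.

If two solids have seven contact points, one rigid motion matches seven pairs of points
together with their tangent planes. This is a condition of codimension at least
$7\cdot5-6=29>28$ on the $1$-jets at fourteen points.

For generic shapes, therefore, no two solids osculate, and any two solids have at most
six contact points, in every configuration. We conclude by Lemma \ref{connected}.
\end{proof}

\end{document}
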